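\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Zero range processes at the condensation threshold]
{Dynamics of zero range processes at the condensation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $1<\alpha<3$ and consider the symmetric, nearest neighbor zero range process on the $d$-dimensional discrete torus of side $L$, with jump rates $g$ such that $g(1)\cdots g(n)$ grows like $n^\alpha$. Let the number of particles lie in the critical window of the condensation transition. For $\alpha>2$ this window contains the critical density. The fluctuations of the stationary state are then stable, and are carried by clusters of size $L^{d/(\alpha-1)}$. We prove that the stationary dynamics has a scaling limit in the time scale $L^{(\alpha+1)/(\alpha-1)}$ if $d=1$, $L^{4/(\alpha-1)}\log L$ if $d=2$, and $L^{2d/(\alpha-1)}$ if $d\ge3$. In dimension one, the density field converges to an ergodic, non-Gaussian diffusion which is reversible with respect to a stable bridge. In higher dimensions, the sizes of the clusters converge to an ergodic, reversible Markov process which does not depend on $d$.
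\end{abstract}

\maketitle

\section{Introduction}

Let $\bb T^d_L$ be the discrete torus with $V=L^d$ sites and fix $\alpha>1$. Place $N$ particles on the torus, and let a site which holds $n$ of them send one particle to each of its neighbors at rate $g(n)$. Assume that $g(1)\cdots g(n)$ is asymptotically proportional to $n^\alpha$. The usual examples are $g(n)=1+\alpha/n$ and $g(n)=(n/(n-1))^\alpha$, $n\ge2$.

In the stationary state, the occupation numbers are independent variables conditioned to add up to $N$, and their common law $\nu$ decays like $n^{-\alpha}$. When $\alpha>2$, this law has a finite mean $\rho_c$. If $N/V$ converges to a density larger than $\rho_c$, the excess of particles sits on a single site, the condensate \cite{gss,al}. When $\alpha\le2$, condensation requires a diverging density. In the whole range $1<\alpha<3$ the variance of $\nu$ is infinite, and the transition takes place in a window of values of $N$ of width $K\asymp V^{1/(\alpha-1)}$. We refer to \cite{emz} for this regime and to \cite{agl1} for $\alpha>3$.

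The rigorous study of the dynamics has concentrated on the condensed phase. Beltr\'an and Landim \cite{bl} proved that, on a fixed set of sites, the condensate moves in the time scale $N^{1+\alpha}$, with rates given by the capacities of the underlying random walk. They asked what happens without reversibility, and what happens when the number of sites grows. The first question was answered in \cite{l,seo}, and the case $\alpha=1$ was treated in \cite{lms}. For the second, Armend\'ariz, Grosskinsky and Loulakis \cite{agl2} showed that if $d=1$, $\alpha>20$ and the density exceeds $\rho_c$, the condensate performs a L\'evy process in the time scale $L^{1+\alpha}$. The formation of the condensate on a fixed set is described in \cite{bjl,bcl}.

The subject of this article is the dynamics at the transition itself. Inside the critical window no site dominates. There are clusters of size $K$, many more clusters of size $K/2$, and so on, and they all exchange particles. There are no metastable wells, and the potential theory of \cite{bl} does not apply. Neither does the Gaussian theory of equilibrium fluctuations \cite[Chapter 11]{kl}, because the compressibility is infinite and the diffusion coefficient vanishes.

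Our main result is that, for every $1<\alpha<3$ and every $d\ge 1$, the stationary process in the critical window has an ergodic scaling limit in the time scale
\begin{equation}
\label{scale}
\theta_L\;\asymp\;
\begin{cases}
L^{(\alpha+1)/(\alpha-1)} & d=1\;,\\
L^{4/(\alpha-1)}\,\log L & d=2\;,\\
L^{2d/(\alpha-1)} & d\ge3\;.
\end{cases}
\end{equation}
In particular, these are the dynamic critical exponents of the model. The time $\theta_L$ is $K^2$ divided by the capacity between two distant sites. For $d=1$ the whole density field converges, and the limit is a diffusion whose invariant measure is the derivative of a stable bridge. For $d\ge2$ the ordered sizes of the clusters converge. The limits depend on $g$ only through $\alpha$.

Non-Gaussian critical dynamics have been derived for spin systems with long range interactions, see \cite{bprs,mw}, and non-Gaussian stationary fluctuations were obtained in \cite{clt} for a critical reaction--diffusion model. We are not aware of an earlier non-Gaussian limit for the critical dynamics of a conservative particle system with fixed, local rates. Infinite dimensional diffusions on ordered masses appear in \cite{pe}, with a different Dirichlet form. As in \cite{za}, the proof goes through the convergence of Dirichlet forms. In contrast with that work, the limiting measure here is not log-concave, and its support contains no smooth profile perturbations of a given configuration. The main difficulty is to show that the natural Dirichlet form has only one possible domain.

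Some questions remain open. For $d\ge2$ we follow the sizes of the clusters and not their positions. Our results imply that the spectral gap is at most of order $\theta_L^{-1}$, but we do not prove the matching lower bound. We also do not treat asymmetric jumps, or initial states far from equilibrium.

The exponent in the first line of \eqref{scale} agrees, for $2<\alpha<3$, with a prediction of Chakraborty, Pradhan and Jain \cite{cpj}, who argued that the critical diffusion coefficient vanishes like $L^{-(3-\alpha)/(\alpha-1)}$. Earlier, Godr\`eche \cite{g} had observed numerically that the critical dynamics on the line is slower than on the complete graph, and had raised the question of the upper critical dimension. His simulations concern $\alpha\ge3$ and non-stationary initial states. In our setting, \eqref{scale} reads $K^{\alpha+1}$, $K^2\log K$ and $K^2$, so that the upper critical dimension is two.

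\section{Notation and results}
\label{sec2}

Fix $d\ge1$ and $1<\alpha<3$, and set $\beta=\alpha-1\in(0,2)$. Let $g:\bb N\to\bb R_+$ satisfy $g(0)=0$ and $g(n)>0$ for $n\ge1$, and let $\nu$ be the probability measure on $\bb N=\{0,1,\dots\}$ proportional to $1/[g(1)\cdots g(n)]$. We assume that, for some $c_0\in(0,\infty)$,
\begin{equation*}
\lim_{n\to\infty}n^\alpha\,\nu(n)\;=\;c_0\;.
\end{equation*}
In particular, $g(n)=\nu(n-1)/\nu(n)$ is bounded.

Let $E_N$ be the set of configurations $\eta\in\bb N^{\bb T^d_L}$ with $N$ particles, and let $\dd_x$ be the configuration with a single particle, placed at $x$. The zero range process $\{\eta(t):t\ge0\}$ has generator
\begin{equation*}
(\mc L_Nf)(\eta)\;=\;\sum_{x\in\bb T^d_L}\sum_{y\sim x}g(\eta_x)\,\{f(\eta-\dd_x+\dd_y)-f(\eta)\}\;,
\end{equation*}
where $y\sim x$ means that $x$ and $y$ are neighbors. It is reversible with respect to
\begin{equation*}
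\mu_N(\eta)\;=\;\frac1{Z_N}\prod_x\nu(\eta_x)\;,\qquad Z_N\;=\;\nu^{*V}(N)\;,
\end{equation*}
and we always start it from $\mu_N$.

Let $G_L$ be the Green function of the torus, that is, the mean zero solution of $\sum_{y\sim x}\{G_L(x)-G_L(y)\}=\one\{x=0\}-V^{-1}$. Set $R_L=L$ if $d=1$ and $R_L=G_L(0)$ if $d\ge2$. Thus $R_L\sim(2\pi)^{-1}\log L$ for $d=2$, and $R_L$ has a positive limit for $d\ge3$. The mass scale, the centering and the time scale are
\begin{equation*}
K\;=\;(c_0V)^{1/\beta}\;,\qquad b_L\;=\;\sum_{n\le K}n\,\nu(n)\;,\qquad\theta_L\;=\;R_L\,K^2\;.
\end{equation*}

We turn to the limiting objects. Let $\bb T=\bb R/\bb Z$. Denote by $\bP$ the law of the Poisson point process $\omega$ on $\bb T\times(0,\infty)$ with intensity $m^{-\alpha}\,dx\,dm$, and by $\bE$ its expectation. The atoms of $\omega$ are written $(x_i,m_i)$, with $m_1>m_2>\cdots$. We call $x_i$ the mark and $m_i$ the mass, and we write $\omega+\dd_{x,m}$ for $\omega$ with the extra atom $(x,m)$. For a bounded function $\varphi$ and an arc $A\subset\bb T$, let
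\begin{equation*}
Y(\varphi)\;=\;\lim_{\delta\to0}\Big\{\sum_{i:\,m_i>\delta}m_i\,\varphi(x_i)-\int_\delta^1m^{-\beta}\,dm\int_{\bb T}\varphi\Big\}\;,
\end{equation*}
and set $S_A=Y(\one_A)$, $S=S_{\bb T}$. The process $x\mapsto S_{[0,x]}$ is stable of index $\beta$, up to a drift, and its jumps are the atoms of $\omega$. Let $p_\ell$ be the density of $S_A$ when $|A|=\ell$, and let $p=p_1$. The set $\{p>0\}$ is $\bb R$ if $\alpha\ge2$, and $(-1/(2-\alpha),\infty)$ if $\alpha<2$.

We assume throughout that $N=N_L$ lies in the \emph{critical window}:
\begin{equation}
\label{window}
\lim_{L\to\infty}\frac{N-Vb_L}{K}\;=\;s\qquad\text{for some $s$ with $p(s)>0$}\;.
\end{equation}
For $\alpha>2$, this means that $(N-\rho_cV)/K$ converges. The choice $N=\lfloor\rho_cV\rfloor$ corresponds to $s=1/(\alpha-2)$. For $\alpha<2$, it means that $N/K$ has a positive limit.

Let $\bP_s$ be the law of the stable bridge, that is, $\bP$ conditioned on $S=s$. Under $\bP_s$, the restriction of $\omega$ to an arc $A$ with $|A|<1$ has density
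\begin{equation}
\label{bridge}
p_{1-|A|}(s-S_A)\,/\,p(s)
\end{equation}
with respect to $\bP$.

For a configuration $\eta$, list the sites $z_1,z_2,\dots$ by decreasing occupation, breaking ties in a fixed way. Put $m^L_i=\eta_{z_i}/K$ and, if $d=1$, $x^L_i=z_i/L$, and complete these sequences with zeros. If $d=1$, define also the density field
\begin{equation*}
Y_L(\varphi)\;=\;\frac1K\sum_x\varphi(x/L)\,(\eta_x-b_L)\;,
\end{equation*}
an element of the Sobolev space $H^{-1}(\bb T)$. The observable $X_L=X_L(\eta)$ and its continuous counterpart $X=X(\omega)$ are
\begin{alignat*}{3}
X_L&=\big(Y_L,(x^L_i,m^L_i)_{i\ge1}\big)\;,&\qquad X&=\big(Y,(x_i,m_i)_{i\ge1}\big)&\qquad&\text{if $d=1$}\;,\\
X_L&=(m^L_i)_{i\ge1}\;,&X&=(m_i)_{i\ge1}&&\text{if $d\ge2$}\;.
\end{alignat*}
Sequences carry the product topology. Denote by $\pi_s$ the law of $X$ under $\bP_s$. We regard $L^2(\pi_s)$ as a subspace of $L^2(\bP_s)$. It is the whole space if $d=1$. If $d\ge2$, the marks are only auxiliary variables.

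The limiting dynamics is defined by a Dirichlet form. We introduce a Hilbert space $\bb H$, a class $\ms C$ of test functions and a gradient $\nabla$.

If $d=1$, $\bb H$ is the space of mean zero functions $u\in H^1(\bb T)$, with $\|u\|^2=\int(u')^2$, and we write $u_i=u(x_i)$. The class $\ms C$ consists of the functions $F=\Psi(Y(\varphi_1),\dots,Y(\varphi_k))$, where the $\varphi_j$ are smooth and $\Psi$ is $C^2$ and bounded together with its derivatives. We set $\nabla F=\sum_j(\partial_j\Psi)\,(\varphi_j-\int\varphi_j)$.

If $d\ge2$, $\bb H=\ell^2$. An element of $\ms C$ is a symmetric $C^2$ function $F$ of an arbitrary finite number of real variables, with two properties. It is bounded, together with its partial derivatives of order one and two, uniformly in the number of variables. Moreover, for some $\delta>0$, it does not change when a variable not larger than $\delta$ is deleted. We evaluate $F$ at the masses of $\omega$ and set $\nabla F=(\partial F/\partial m_i)_{i\ge1}$.

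In both cases $\sup_i|u_i|\le\|u\|$, and we define
\begin{equation*}
\mc E(F)\;=\;\bE_s\big[\,\|\nabla F\|^2\,\big]\;,\qquad F\in\ms C\;.
\end{equation*}

\begin{theorem}
\label{t1}
The form $\mc E$ is well defined and closable in $L^2(\pi_s)$. Its closure $(\mc E,\ms D)$ is a Dirichlet form. The associated Markov semigroup $\{P_t:t\ge0\}$ is ergodic: $P_tF\to\bE_s[F]$ in $L^2(\pi_s)$ as $t\uparrow\infty$.
\end{theorem}

Denote by $\{X(t):t\ge0\}$ the stationary, reversible Markov process with marginal $\pi_s$ and semigroup $P_t$. The main result of the article is the following.

\begin{theorem}
\label{t2}
Let $d\ge1$ and $1<\alpha<3$, and assume \eqref{window}. As $L\uparrow\infty$, the finite dimensional distributions of $\{X_L(\eta(t\theta_L)):t\ge0\}$ converge to those of $\{X(t):t\ge0\}$. If $d=1$, moreover, for every $T>0$ the density field $Y_L(\eta(t\theta_L))$ converges in law in $D([0,T],H^{-2}(\bb T))$, and the limit has continuous paths.
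\end{theorem}

Since the limit is ergodic, $\theta_L$ is the only time scale in which macroscopic observables evolve.

\begin{corollary}
\label{c1}
Let $\Phi$ be bounded and continuous. The covariance of $\Phi(X_L(\eta(0)))$ and $\Phi(X_L(\eta(t_L)))$ converges to the variance of $\Phi$ under $\pi_s$ if $t_L/\theta_L\to0$, and to $0$ if $t_L/\theta_L\to\infty$.
\end{corollary}

\begin{remark}
For $d=1$, $\|\nabla F\|$ is the $L^2(\bb T)$ norm of the derivative of $F$ with respect to the height function $x\mapsto S_{[0,x]}$. With a Brownian bridge in place of the stable one, the same form would define the usual Ornstein--Uhlenbeck fluctuation field.
\end{remark}

To prove Theorem \ref{t2}, we examine the limit points of the resolvent of the particle system. Such a limit point inherits from the discrete model only one kind of regularity: it is differentiable when mass is moved from one atom to another. To state this precisely, write $u(\omega,x_i)$ for $u_i(\omega)$. We say that $u\in L^2(\pi_s;\bb H)$ is a \emph{weak gradient} of $F\in L^2(\pi_s)$ if the following holds for $\bP\otimes dx\otimes dy$-almost every $(\omega,x,y)$ such that $r=s-S(\omega)>0$. With $\omega_t=\omega+\dd_{x,t}+\dd_{y,r-t}$,
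\begin{equation}
\label{weak}
\frac d{dt}\,F(\omega_t)\;=\;u(\omega_t,x)-u(\omega_t,y)\qquad\text{in the sense of distributions on $(0,r)$}\;.
\end{equation}
By \eqref{mecke2} below, this does not depend on the versions of $F$ and $u$. The identification of the limit rests on the next result.

\begin{theorem}
\label{t3}
A bounded function $F$ which has a weak gradient $u$ belongs to $\ms D$, and $\nabla F=u$.
\end{theorem}

We approximate $F$ by its conditional expectation given the sums $S_A$ over short arcs, and we average over the partition. It suffices to bound the energy of these approximations by a fixed multiple of $\bE_s\|u\|^2$. This scheme is modelled on the discrete convolutions used in analysis on metric spaces \cite{hkst}. The bound comes from an estimate, proved in Section \ref{sec4}, on the derivative of a conditional expectation with respect to the conserved quantity. Such derivatives also appear in the martingale method of Lu and Yau \cite{ly}. Here the estimate has to be uniform over all values of the conserved quantity, from the fluid phase to the condensed one, because every cluster is a condensate when seen in a short enough arc.

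\section{The stationary measure $\mu_N$}
\label{sec3}

We collect in this section the static facts needed later. Recall Mecke's formula \cite{lp}: for a Poisson process with intensity $\Lambda$, the expectation of $\sum_{a\in\omega}\Phi(a,\omega-\dd_a)$ is $\int\Lambda(da)\,\bE[\Phi(a,\omega)]$. We use three standard properties of the bridge $\bP_s$, see \cite{ka,pi}.

First, given the masses, the marks are independent and uniform.

Second, let $A_1,\dots,A_n$ be a partition of $\bb T$ into arcs of length $\ell=1/n$. The vector $\bS=(S_{A_1},\dots,S_{A_n})$ has a density $\rho$ proportional to $\prod_jp_\ell(t_j)$ on the hyperplane $\sum_jt_j=s$. Given $\bS$, the restrictions of $\omega$ to the arcs are independent, and the $j$-th one has law $\bP[\,\cdot\,|\,S_{A_j}]$.

Third, Mecke's formula conditioned on $S=s$ reads, with $r=s-S(\omega)$ and $\Phi\ge0$,
\begin{equation}
\label{mecke1}
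\bE_s\Big[\sum_i\Phi(x_i,m_i,\omega^i)\Big]\;=\;\frac1{p(s)}\int_{\bb T}\bE\big[\,r^{-\alpha}\,\Phi(y,r,\omega)\,;\,r>0\,\big]\,dy\;.
\end{equation}
Here $\omega^i$ is $\omega$ without its $i$-th atom. Removing two atoms, we get
\begin{equation}
\label{mecke2}
\begin{split}
&\bE_s\Big[\sum_{i\ne j}(m_im_j)^\alpha\,\Phi(x_i,x_j,m_i,m_j,\omega^{ij})\Big]\\
&\qquad=\;\frac1{p(s)}\int_{\bb T^2}\bE\Big[\int_0^r\Phi(x,y,t,r-t,\omega)\,dt\,;\,r>0\Big]\,dx\,dy\;.
\end{split}
\end{equation}

The density \eqref{bridge} is bounded on each half of $\bb T$. Hence, under $\bP_s$, the number of masses larger than $\delta$ has moments of all orders, and $Y(\varphi)\to0$ in probability as $\|\varphi\|_\infty\to0$.

\begin{proposition}
\label{p31}
Assume \eqref{window}. Then $KZ_N\to p(s)$, and the following holds under $\mu_N$.
\begin{enumerate}
\item[(a)] There is a constant $C$ such that the marginal on any set of at most $2V/3$ sites is bounded by $C$ times the product measure.
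\item[(b)] For $\delta>0$, each moment of the number of sites with $\eta_x\ge\delta K$ is bounded uniformly in $L$.
\item[(c)] The law of $X_L$ converges to $\pi_s$.
\end{enumerate}
The same statements hold with $N-1$ in place of $N$.
\end{proposition}

\begin{proof}
By the choice of $K$,
\begin{equation}
\label{nu}
VK\,\nu(n)\;=\;(1+o(1))\,(n/K)^{-\alpha}\qquad\text{uniformly in $n\ge\delta K$}\;.
\end{equation}
Gnedenko's local limit theorem \cite[\S50]{gk} states that, if $j/V\to\ell\in(0,1]$,
\begin{equation*}
\sup_n\big|\,K\nu^{*j}(n)-p_\ell\big((n-jb_L)/K\big)\,\big|\;\longrightarrow\;0\;.
\end{equation*}
This gives the limit of $KZ_N$. The marginal of $\mu_N$ on a set $B$ has density $Z_N^{-1}\nu^{*(V-|B|)}(N-\sum_{x\in B}\eta_x)$ with respect to the product measure, which proves (a). Splitting the torus in two parts, we deduce (b) from (a) and \eqref{nu}.

To prove (c), give each site the mark $x^1/L$, where $x^1$ is its first coordinate. Under the product measure, the marked masses and the centered partial sums converge jointly to $\omega$ and $x\mapsto S_{[0,x]}$, see \cite[Chapter 7]{res}. Let $B$ be the set of sites with mark in an arc $A$, $|A|<1$. By the local limit theorem, the above density is uniformly close to \eqref{bridge}, evaluated at the centered sum over $B$. The contribution of $B$ to $X_L$ thus converges to the contribution of $A$ to $X$ under $\bP_s$. By (a), the contribution of the other sites is small in probability when $|A|$ is close to $1$.
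\end{proof}

We shall also need the behavior of $p$ at infinity. The density $p$ is smooth, $p(t)\sim t^{-\alpha}$ as $t\uparrow\infty$ \cite[\S14]{sato}, and
\begin{equation}
\label{tail}
p'(t)\;=\;O(t^{-\alpha-1})\;.
\end{equation}
Indeed, separating the masses smaller and larger than $1$, we see that $p$ is the convolution of a Schwartz function with a compound Poisson law whose density on $(1,\infty)$ is $O(t^{-\alpha})$. Hence $p''(t)=O(t^{-\alpha})$. By Mecke's formula,
\begin{equation*}
t\,p(t)\;=\;\int_0^\infty m^{-\beta}\,\big\{p(t-m)-p(t)\one\{m\le1\}\big\}\,dm\;.
\end{equation*}
Differentiating in $t$ and integrating by parts on $\{m>1\}$, we obtain \eqref{tail}.

\section{Adding mass to the stable process}
\label{sec4}

In this section the reference measure is the unconditioned law $\bP$, and constants depend only on $\alpha$ unless otherwise stated. Let $F$ be a bounded function of $\omega$. We say that $u=(u_i(\omega))_{i\ge1}$ is a \emph{free gradient} of $F$ if $u^*=\sup_i|u_i|$ belongs to $L^2(\bP)$ and if, for almost every $(\omega,x)$, the function $m\mapsto F(\omega+\dd_{x,m})$ has distributional derivative $u(\omega+\dd_{x,m},x)$ on $(0,\infty)$.

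\begin{proposition}
\label{p41}
There is a finite constant $C_0$, which depends only on $\alpha$, with the following property. Let $F$ be bounded with free gradient $u$, and let $c\in L^2(\bP)$. Then $f(t)=\bE[F\,|\,S=t]$ has a locally absolutely continuous version on $\{p>0\}$, and almost everywhere
\begin{equation*}
\big|\,f'(t)-\bE[c\,|\,S=t]\,\big|\;\le\;C_0\,\bE\Big[\sup_i|u_i-c|^2\,\Big|\,S=t\Big]^{1/2}\;.
\end{equation*}
The same holds, with the same constant, for the process restricted to any arc.
\end{proposition}

The last assertion follows from the first by the change of variables $(x,m)\mapsto(x/\ell,\ell^{-1/\beta}m)$, which sends the process on an arc of length $\ell$ to the process on $\bb T$ and multiplies $f'$ and $u$ by the same factor.

The proof distributes an infinitesimal increment of $S$ among the atoms, with signed weights which add up to one, and then bounds the total variation of these weights. It takes three lemmata. The first one says that an atom of vanishing mass has no effect.

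\begin{lemma}
\label{l42}
For all $j\ge1$ and $M>0$, the function $\bE[u^*(\omega+\dd_{y_1,v_1}+\dots+\dd_{y_j,v_j})]$ is Lebesgue integrable on $(\bb T\times(0,M])^j$. For almost every $(\omega,x,m)$,
\begin{equation}
\label{create}
F(\omega+\dd_{x,m})\;=\;F(\omega)+\int_0^mu(\omega+\dd_{x,v},x)\,dv\;.
\end{equation}
\end{lemma}

\begin{proof}
By Mecke's formula, the integral is at most $\bE[u^*\,(\sum_im_i^\alpha\one\{m_i\le M\})^j]$. This is finite because the sum has moments of all orders. Therefore \eqref{create} holds with some bounded function $F_0(\omega,x)$ in place of $F(\omega)$.

Let $B\subset\bb T$ be measurable, and let $\Xi$ be a bounded function of the atoms with mass larger than $\delta_0$. For $\delta<\delta_0$, by Mecke's formula,
\begin{equation*}
\frac1\delta\int_0^\delta\!\!\int_B\bE[\,\Xi(\omega)F(\omega+\dd_{x,m})\,]\,dx\,dm\;=\;\bE\Big[\,\Xi\,F\;\frac1\delta\sum_im_i^\alpha\,\one\{m_i<\delta,\,x_i\in B\}\Big]\;.
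\end{equation*}
As $\delta\downarrow0$, the left hand side tends to $\int_B\bE[\Xi F_0]\,dx$. The normalized sum on the right has mean $|B|$ and variance at most $\delta^\beta$, so the right hand side tends to $|B|\,\bE[\Xi F]$. Hence $F_0=F$.
\end{proof}

To order the atoms in a size-biased way \cite{ppy}, we need a process with finite total mass. For $0<\eps<1$, let
\begin{equation*}
k(m)\;=\;\max\{m,\eps\}^{-\beta}\;,\qquad e_\eps\;=\;\int_0^1k(m)\,dm\;.
\end{equation*}
Write $\omega=\omega^0+\omega^1$, where $\omega^0$ and $\omega^1$ are independent Poisson processes and $\omega^1$ has intensity $k(m)\,m^{-1}\,dx\,dm$. Then $S=S^0+S^1$, where $S^1+e_\eps$ is the total mass of $\omega^1$, and $S^0$ has mean zero and variance at most $C\eps^{2-\beta}$.

Let $q$ be the density of $S^1$. The modulus of its Fourier transform at $\xi$ is $\exp\{-\int(1-\cos\xi m)\,k(m)\,m^{-1}\,dm\}$. It decreases as $\eps\downarrow0$, and it is $O(|\xi|^{-3})$ as soon as $\eps^{-\beta}\ge3$. Hence $q\to p$ and $q'\to p'$ uniformly as $\eps\downarrow0$.

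We use Yamazato's theorem \cite{y}: an infinitely divisible law whose L\'evy measure is carried by $(0,\infty)$ and has the form $k(m)\,m^{-1}\,dm$, with $k$ nonincreasing, is unimodal. It applies to $q(t)$, and also to $e^{-t}q(t)$, for which $k(m)$ is replaced by $e^{-m}k(m)$. In particular, $\{q>0\}=(-e_\eps,\infty)$ and $\int|q'|=2\max q\le C$.

Since $e^{-t}p(t)$ is integrable, its derivative is positive somewhere. Fix $t_1$ with $p'(t_1)>p(t_1)>0$, and $t_0<t_1$ with $p(t_0)>0$. For small $\eps$ we have $q'(t_1)>q(t_1)$, so that by unimodality
\begin{equation}
\label{left}
q(t')\;\le\;e^{t'-t}\,q(t)\qquad\text{for $t'\le t\le t_1$}\;.
\end{equation}
Fix $T>t_1$. By \eqref{tail}, if $\eps$ is small enough, depending on $T$, then
\begin{equation}
\label{right}
C^{-1}\le(1+|t|)^\alpha\,q(t)\le C\;,\qquad|q'(t)|\le C\,(1+|t|)^{-\alpha-1}\qquad\text{for $t_0\le t\le T$}\;,
\end{equation}
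where $C$ does not depend on $T$. We take $\eps$ this small, and we consider only levels $\sigma\in(-e_\eps,T]$.

Let $Q_\sigma$ be the law of $\omega^1$ given $S^1=\sigma$. List the atoms of $\omega^1$ in size-biased order, $(\tilde x_1,\tilde m_1),(\tilde x_2,\tilde m_2),\dots$, and put $\sigma_j=\sigma-\tilde m_1-\dots-\tilde m_j$. Let
\begin{equation*}
\lambda(\sigma,m)\;=\;k(m)\,q(\sigma-m)\;,\qquad Z(\sigma)\;=\;\int_0^\infty\lambda(\sigma,m)\,dm\;=\;(\sigma+e_\eps)\,q(\sigma)\;.
\end{equation*}
By Mecke's formula, under $Q_\sigma$ the mark $\tilde x_1$ is uniform, $\tilde m_1$ is independent of it and has density $\lambda(\sigma,\cdot)/Z(\sigma)$, and given these two variables the other atoms have law $Q_{\sigma_1}$. Thus $\{\sigma_j\}$ is a Markov chain which decreases to $-e_\eps$.

Let $t_2\ge2+2|t_1|$ be a constant, to be chosen in Lemma \ref{l44}, and define
\begin{gather*}
\tau(\sigma)\;=\;\frac\beta\sigma\,\one\{\sigma>t_2\}\;,\qquad
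J(\sigma,m)\;=\;\int_m^\infty\{-k'(v)-\tau(\sigma)k(v)\}\,q(\sigma-v)\,dv\;,\\
\varrho(\sigma,m)\;=\;\frac{J(\sigma,m)}{\lambda(\sigma,m)}\;,\qquad\varrho_j\;=\;\varrho(\sigma_{j-1},\tilde m_j)\;,\qquad\Pi_j\;=\;\varrho_1\cdots\varrho_j\;,\qquad\Pi_0=1\;.
\end{gather*}
We have $0\le-k'\le(\beta/\eps)\,k$. By \eqref{left} and \eqref{right}, $\int_{-\infty}^tq\le C(T)\,q(t)$ for $t\le T$. Hence $\varrho$ is bounded, by a constant which depends on $\eps$ and $T$.

\begin{lemma}
\label{l43}
For almost every $\omega^0$, the function $f(\sigma)=Q_\sigma[F(\omega^0+\cdot)]$ has a locally absolutely continuous version on $(-e_\eps,T]$. For almost every $\sigma$ and every $j\ge0$,
\begin{equation*}
\Big|\,f'(\sigma)-Q_\sigma\Big[\sum_{i=1}^j\Pi_{i-1}(1-\varrho_i)\,\tilde u_i+\Pi_j\,\tilde u_{j+1}\Big]\,\Big|\;\le\;\frac{2\beta}\eps\,\|F\|_\infty\,Q_\sigma\big[\,|\Pi_j|\,\big]\;,
\end{equation*}
where $\tilde u_i=u(\omega^0+\omega^1,\tilde x_i)$.
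\end{lemma}

\begin{proof}
We drop $\omega^0$ from the notation. Let
\begin{equation*}
f^{x,m}(t)=Q_t[F(\cdot+\dd_{x,m})]\;,\qquad\Phi(t,m)=\int_{\bb T}f^{x,m}(t)\,dx\;,
\end{equation*}
and let $U(t,m)=\int Q_t[u(\cdot+\dd_{x,m},x)]\,dx$. By Lemma \ref{l42}, $q(t)U(t,m)$ is integrable on bounded sets and we may take $\Phi(t,m)=f(t)+\int_0^mU(t,v)\,dv$. Conditioning on the first atom, we get
\begin{equation}
\label{pick}
Z(\sigma)\,f(\sigma)\;=\;\int_{-\infty}^\sigma k(\sigma-t)\,q(t)\,\Phi(t,\sigma-t)\,dt\;.
\end{equation}
The right hand side is absolutely continuous in $\sigma$, with derivative
\begin{equation*}
k(0)q(\sigma)f(\sigma)+\int_0^\infty\big\{k'(m)\,\Phi(\sigma-m,m)+k(m)\,U(\sigma-m,m)\big\}\,q(\sigma-m)\,dm\;.
\end{equation*}
The case $F=1$ gives $Z'$. Therefore $f$ is locally absolutely continuous and
\begin{equation}
\label{first}
Z(\sigma)\,\big\{f'(\sigma)-Q_\sigma[\tilde u_1]\big\}\;=\;\int_0^\infty[-k'(v)]\,q(\sigma-v)\,\{f(\sigma)-\Phi(\sigma-v,v)\}\,dv\;.
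\end{equation}
As $0\le-k'\le(\beta/\eps)k$, this proves the lemma for $j=0$.

By Mecke's formula and Lemma \ref{l42}, the same argument applies to $F$ with any finite number of atoms added, for Lebesgue-almost every choice of these atoms. In particular, $\partial_t\Phi(t,m)=\int(f^{x,m})'(t)\,dx$ exists, and $q\,\partial_t\Phi$ is integrable on bounded sets. Thus $\Phi$ belongs to $W^{1,1}(I\times(0,M))$ for every compact interval $I\subset(-e_\eps,T]$ and every $M$, and its trace on $\{m=0\}$ is $f$. It follows that, for almost every $\sigma$,
\begin{equation*}
f(\sigma)-\Phi(\sigma-v,v)\;=\;\int_0^v(\partial_t\Phi-U)(\sigma-m,m)\,dm\;.
\end{equation*}
By \eqref{pick}, we may replace $-k'$ by $-k'-\tau(\sigma)k$ in \eqref{first}. Inserting the last identity and using Fubini's theorem, we find that the right hand side of \eqref{first} equals $\int J(\sigma,m)\,(\partial_t\Phi-U)(\sigma-m,m)\,dm$. The integrals converge absolutely because $\int_{-\infty}^tq\le C(T)q(t)$. In other words,
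\begin{equation*}
f'(\sigma)\;=\;Q_\sigma\big[\,(1-\varrho_1)\,\tilde u_1+\varrho_1\,(f^{\tilde x_1,\tilde m_1})'(\sigma_1)\,\big]\;.
\end{equation*}
We iterate this identity $j$ times, and apply the case $j=0$ to the last derivative.
\end{proof}

The weights $\Pi_{i-1}(1-\varrho_i)$, $1\le i\le j$, and $\Pi_j$ add up to one. Let
\begin{equation*}
w\;=\;|\varrho|+|1-\varrho|\;\ge\;1\;,\qquad w_i\;=\;w(\sigma_{i-1},\tilde m_i)\;.
\end{equation*}
By induction on $j$, the sum of the absolute values of the weights is at most $w_1\cdots w_j$. The next lemma controls this product.

\begin{lemma}
\label{l44}
One can choose $t_2$ and a bounded function $\psi\ge1$, both depending only on $\alpha$, in such a way that for all $\sigma\in(-e_\eps,T]$,
\begin{equation}
\label{super}
\int_0^\infty\big\{w(\sigma,m)^2\,\psi(\sigma-m)-\psi(\sigma)\big\}\,\lambda(\sigma,m)\,dm\;\le\;0\;.
\end{equation}
\end{lemma}

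\begin{proof}
We take $\psi(\sigma)=\exp\{\Lambda\,(\min\{\sigma,t_2\}-t_0)_+\}$. The constant $t_2$ is chosen first and $\Lambda$ afterwards. We require that $\psi(t_2)\ge18\,\psi(t_1)$. Write $t=\sigma-m$. Since $w\le1+2\min\{|\varrho|,|1-\varrho|\}$,
\begin{equation}
\label{w}
(w^2-1)\,\lambda\;\le\;4\,\min\Big\{\,|J|+\frac{J^2}\lambda\;,\;|\lambda-J|+\frac{(\lambda-J)^2}\lambda\,\Big\}\;.
\end{equation}
An integration by parts gives
\begin{equation}
\label{parts}
(\lambda-J)(\sigma,m)\;=\;\int_m^\infty k(v)\,\{q'(\sigma-v)+\tau(\sigma)q(\sigma-v)\}\,dv\;.
\end{equation}
Note also that $k(v)\le k(m)^{1/2}v^{-\beta/2}$ for $v\ge m$, and that $\beta/2<1$.

\smallskip\noindent\emph{The case $\sigma>t_2$.} Fix $\gamma$ with $\beta/2<\gamma<\min\{\beta,1\}$. The constants in this case do not depend on $t_2$. For $v\ge\sigma/2$ we have $-k'(v)-\tau k(v)=\beta v^{-\alpha}(\sigma-v)/\sigma$. Hence
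\begin{equation}
\label{J}
|J(\sigma,m)|\;\le\;\frac\beta{\sigma\,m^\alpha}\int_{-\infty}^t|t'|\,q(t')\,dt'\qquad\text{for $m\ge\sigma/2$}\;.
\end{equation}

If $t\le t_1$, the last integral is at most $(1+|t|)\,q(t)$ by \eqref{left}, and $m\ge1+|t|$. Thus $|\varrho|\le\beta/\sigma\le1$ and $w\le3$.

If $t_1<t\le\sigma/2$, the integral in \eqref{J} is at most $C\sigma^{1-\gamma}$ by \eqref{left} and \eqref{right}. Thus $|J|\le C\sigma^{-\alpha-\gamma}$, while $\lambda\ge C^{-1}\sigma^{-\alpha-\beta}$. By \eqref{w}, the integral of $(w^2-1)\lambda$ over this range is at most $C(\sigma^{-\beta-\gamma}+\sigma^{-2\gamma})$.

If $m<\sigma/2$, we split the integral \eqref{parts} at $v=\sigma/2$. The part $v>\sigma/2$ equals $(\lambda-J)(\sigma,\sigma/2)$, which is $O(\sigma^{-\alpha-\gamma})$. By \eqref{right}, the other part is at most $C\sigma^{-\alpha-1}k(m)^{1/2}\sigma^{1-\beta/2}$. Since $k(m)\ge\sigma^{-\beta}$ and $\gamma<\beta$,
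\begin{equation*}
|\lambda-J|\;\le\;C\,k(m)^{1/2}\,\sigma^{-\alpha-\gamma+\beta/2}\;,\qquad\text{while}\qquad\lambda\;\ge\;C^{-1}k(m)\,\sigma^{-\alpha}\;.
\end{equation*}
By \eqref{w}, this range also contributes at most $C(\sigma^{-\beta-\gamma}+\sigma^{-2\gamma})$.

Now $\psi(\sigma)=\psi(t_2)=\max\psi$, and $w^2\psi(t)\le\psi(t_2)/2$ for $t\le t_1$. The integral of $\lambda$ over $t_0\le t\le t_1$ is at least $C^{-1}\sigma^{-\beta}$. The left hand side of \eqref{super} is therefore at most $\psi(t_2)\{C\sigma^{-2\gamma}-C^{-1}\sigma^{-\beta}\}$. As $2\gamma>\beta$, this is negative if $t_2$ is large. We fix such a $t_2$.

\smallskip\noindent\emph{The case $\sigma\le t_2$.} Here $\tau=0$. If $t\le t_1$, $q$ is nondecreasing on $(-\infty,t]$, so that $0\le J\le q(t)\int_m^\infty(-k')=\lambda$ and $w=1$. Since $\psi$ is nondecreasing, this proves \eqref{super} for $\sigma\le t_1$.

Let $t_1<\sigma\le t_2$. As $q'$ is bounded and integrable, \eqref{parts} gives $|\lambda-J|\le Ck(m)^{1/2}$. For $t>t_1$ we also have $\lambda\ge C^{-1}k(m)$, whence $(w^2-1)\lambda\le C(1+m^{-\beta/2})$. Let $h=t_1-t_0$. Then $\psi(t)/\psi(\sigma)\le e^{-\Lambda\min\{m,h\}}$. Moreover, if $t_0\le t\le t_0+h/2$, then $m\ge h/2$ and $\lambda\ge C^{-1}$. The left hand side of \eqref{super}, divided by $\psi(\sigma)$, is thus at most
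\begin{equation*}
C\int_0^{t_2-t_1}(1+m^{-\beta/2})\,e^{-\Lambda\min\{m,h\}}\,dm\;-\;C^{-1}\,(1-e^{-\Lambda h/2})\;.
\end{equation*}
This is negative for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p41}]
By Lemma \ref{l44}, $(w_1\cdots w_j)^2\,\psi(\sigma_j)$ is a supermartingale. Hence $Q_\sigma[(w_1\cdots w_j)^2]\le C_0^2:=\max\psi$. Furthermore, $J(\sigma,\cdot)=0$ when $\sigma+e_\eps\le\eps$, because $k'$ vanishes on $(0,\eps)$. Thus $\Pi_j=0$ for $j$ large, almost surely. Since $\Pi_j$ is bounded in $L^2$, $Q_\sigma[|\Pi_j|]\to0$.

Let $O=\sup_i|u_i-c|$. The weights in Lemma \ref{l43} add up to one. Subtracting $Q_\sigma[c]$, using the Cauchy--Schwarz inequality and letting $j\uparrow\infty$, we get, for almost all $\omega^0$ and $\sigma\le T$,
\begin{equation}
\label{eps}
\Big|\,\frac d{d\sigma}\,Q_\sigma[F(\omega^0+\cdot)]-Q_\sigma[c(\omega^0+\cdot)]\,\Big|\;\le\;C_0\,Q_\sigma[O^2(\omega^0+\cdot)]^{1/2}\;.
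\end{equation}

It remains to let $\eps\downarrow0$. Fix a compact interval $I\subset\{p>0\}$ and take $T>1+\max I$. The event $\mc G=\{|S^0|\le\eps^{(2-\beta)/4}\}$ has probability tending to one. For $W\in L^1(\bP)$ and $t\in I$, let $[W]_\eps(t)$ be the expectation over $\omega^0$ of $\one_{\mc G}\,Q_{t-S^0}[W(\omega^0+\cdot)]$. Given $\omega^0$, the variable $S$ has density $q(\cdot-S^0)$, so that
\begin{equation*}
[W]_\eps(t)\;=\;\bE\Big[\,W\,\one_{\mc G}\,\frac{p(t)}{q(t-S^0)}\,\Big|\,S=t\Big]\;.
\end{equation*}
The ratio tends to $1$ uniformly on $I\times\mc G$. Hence $[W]_\eps\to\bE[W\,|\,S=\cdot\,]$ in $L^1(I)$. By \eqref{eps} and Jensen's inequality, $|[F]_\eps'-[c]_\eps|\le C_0\,[O^2]_\eps^{1/2}$ on $I$. The proposition follows by passing to the limit in the sense of distributions.
\end{proof}

\section{The limiting Dirichlet form}
\label{sec5}

In this section we prove Theorems \ref{t1} and \ref{t3}. We start by writing \eqref{weak} as an integration by parts formula. Let $\Xi$ be a bounded continuous function of the sequence of atoms, and let $\psi(x,y,m,m')$ be smooth with compact support in $\bb T^2\times(0,\infty)^2$. By \eqref{mecke2}, $u$ is a weak gradient of $F$ if and only if, for all such $\Xi$ and $\psi$,
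\begin{equation}
\label{ibp}
\bE_s\Big[\sum_{i\ne j}(m_im_j)^\alpha\,\Xi(\omega^{ij})\,\big\{F\,(\partial_m-\partial_{m'})\psi+(u_i-u_j)\,\psi\big\}\Big]\;=\;0\;,
\end{equation}
where $\psi$ and its derivatives are evaluated at $(x_i,x_j,m_i,m_j)$. For $d\ge2$, since $F$ and $u$ do not depend on the marks, it is enough to take $\Xi$ and $\psi$ independent of the marks.

\begin{lemma}
\label{l51}
A function has at most one weak gradient. The form $\mc E$ is well defined and closable, its closure is a Dirichlet form, and $\nabla F$ is the weak gradient of $F$ for every $F\in\ms D$.
\end{lemma}

\begin{proof}
If $F=0$, then by \eqref{weak} and \eqref{mecke2}, $u_i=u_j$ for all $i,j$, almost surely. This forces $u=0$. For $d\ge2$ the reason is that $u\in\ell^2$. For $d=1$, $u$ is continuous with mean zero and the marks are dense.

By the chain rule, $\nabla F$ is a weak gradient of $F\in\ms C$. The number of masses larger than $\delta$ has all moments, so \eqref{ibp} is preserved when $F$ and $u$ converge in $L^2$. Together with uniqueness, this shows that $\mc E$ is well defined and closable, and proves the last assertion. Finally, $\ms C$ is an algebra which contains the constants and generates the $\sigma$-field of $X$, so it is dense. It is stable under composition with smooth contractions, which decrease $\mc E$. The closure is thus a Dirichlet form \cite[Theorem 3.1.1]{fot}.
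\end{proof}

For the rest of the section, $F$ is a bounded function with weak gradient $u$. Fix $n\ge3$, $\ell=1/n$, and a partition $A_1,\dots,A_n$ of $\bb T$ into consecutive arcs of length $\ell$. Recall from Section \ref{sec3} the vector $\bS$ and its density $\rho$. The set $\ms O=\{\rho>0\}$ is either the hyperplane $\sum_jt_j=s$ or an open simplex in it. Define $f$ on $\ms O$ by
\begin{equation*}
f(\bS)\;=\;\bE_s[F\,|\,\bS]\;.
\end{equation*}
Functions on the hyperplane are extended to $\bb R^n$ as constants in the direction $(1,\dots,1)$.

\begin{lemma}
\label{l52}
The function $f$ belongs to $W^{1,2}_{\rm loc}(\ms O)$. For all $j\ne k$ and $c\in L^2(\bP_s)$,
\begin{equation*}
\big|(\partial_j-\partial_k)f(\bS)\big|\;\le\;2C_0\,\bE_s\big[\,O^2\,\big|\,\bS\,\big]^{1/2}\;,\qquad O\;=\;\sup_{i:\,x_i\in A_j\cup A_k}|u_i-c|\;.
\end{equation*}
\end{lemma}

\begin{proof}
We use an atom outside $B=A_j\cup A_k$ as a reservoir. Let $\omega''$, $\omega_j$, $\omega_k$ be independent, with the laws of the restrictions of $\bP$ to $B^c$, $A_j$, $A_k$. Write $S_j$, $S_k$ for the sums of $\omega_j$, $\omega_k$. Fix $\omega''$ and $y\in B^c$, and let $s''=s-S_{B^c}(\omega'')$. When $r=s''-S_j-S_k$ is positive, put
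\begin{equation*}
\hat\omega\;=\;\omega''+\omega_j+\omega_k+\dd_{y,r}\;.
\end{equation*}
Take $\chi\in C_c^\infty(-\infty,s'')$, always evaluated at $S_j+S_k$, and let $\hat F=\chi\,F(\hat\omega)$.

By \eqref{weak}, for almost every $(\omega'',y,\omega_k)$, the function $\omega_j\mapsto\hat F$ has the free gradient
\begin{equation*}
\hat u(x)\;=\;\chi\,\{u(\hat\omega,x)-u(\hat\omega,y)\}+\chi'\,F(\hat\omega)\;.
\end{equation*}
The required square integrability follows from \eqref{mecke1}, since $r^{-\alpha}$ is bounded below on the support of $\chi$. Define $\hat c$ by the same formula with $c(\hat\omega)$ in place of $u(\hat\omega,x)$, so that $|\hat u-\hat c|\le|\chi|\,O(\hat\omega)$ at all atoms in $B$.

We apply Proposition \ref{p41} in $\omega_j$ and then average over $\omega_k$ given $S_k$. With $\hat f(S_j,S_k)=\bE[\hat F\,|\,S_j,S_k]$, this gives
\begin{equation*}
\big|\,\partial_j\hat f-\bE[\hat c\,|\,S_j,S_k]\,\big|\;\le\;C_0\,|\chi|\;\bE[O(\hat\omega)^2\,|\,S_j,S_k]^{1/2}\;.
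\end{equation*}
The same bound holds for $\partial_k\hat f$, with the same $\hat c$, and $\hat c$ cancels in the difference. Therefore, for almost every $r$, $\hat f$ is locally absolutely continuous on the line $S_j+S_k=s''-r$, and its derivative in the direction $e_j-e_k$ is bounded by twice the right hand side.

On this line $\chi$ is constant, and $\hat f$ equals $\chi$ times $\bE_s[F\,|\,\omega',S_j]$. Here $\omega'$ is the restriction of $\omega$ to $B^c$, evaluated at $\omega''+\dd_{y,r}$. By Mecke's formula and \eqref{bridge}, a property which holds for almost every $(\omega'',y,r)$ holds for $\bP_s$-almost every $\omega'$. Since $\chi$ is arbitrary, we have shown that $\bE_s[F\,|\,\omega',S_j]$ is locally absolutely continuous in $S_j$, with derivative bounded by $2C_0\,\bE_s[O^2\,|\,\omega',S_j]^{1/2}$. To conclude, we average over $\omega'$ given $\bS$. This conditional law does not depend on $(S_j,S_k)$.
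\end{proof}

The function $f$ can be approximated by smooth ones. There are cutoffs $\chi\in C_c^\infty(\ms O)$, with $0\le\chi\le1$, which tend to $1$ and satisfy $\int|\nabla\chi|^2\rho\to0$. Indeed, at infinity we use that $\rho$ is integrable, and at the boundary of the simplex that $p_\ell$, being smooth, vanishes to infinite order. As $f$ is bounded and $\rho$ is continuous and positive on $\ms O$, mollifying $\chi f$ we obtain functions $\Psi\in C_c^\infty(\ms O)$ such that
\begin{equation}
\label{smooth}
\int_{\ms O}\big\{(\Psi-f)^2+|\nabla\Psi-\nabla f|^2\big\}\,\rho\;\longrightarrow\;0\;.
\end{equation}

The sums $S_{A_j}$ are not smooth functions of $\omega$ in the sense of $\ms C$, and we regularize $f(\bS)$ by averaging over the partition. If $d=1$, we rotate the arcs by $\vartheta\in[0,\ell)$, and denote by $f^\vartheta$, $\bS^\vartheta$ the corresponding objects. If $d\ge2$, we average over the marks. Thus we set
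\begin{equation*}
F_n\;=\;\frac1\ell\int_0^\ell f^\vartheta(\bS^\vartheta)\,d\vartheta\quad\text{if $d=1$}\;,\qquad F_n\;=\;\bE_s[f(\bS)\,|\,X]\quad\text{if $d\ge2$}\;.
\end{equation*}

\begin{lemma}
\label{l53}
The function $F_n$ belongs to $\ms D$, and $\mc E(F_n)\le C\,\bE_s\|u\|^2$, where $C$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
We use repeatedly the lower semicontinuity of a closed form: an $L^2$ limit of elements of $\ms D$ with bounded energy belongs to $\ms D$, and its energy is at most the limit inferior of the energies.

\smallskip\noindent\emph{The case $d=1$.} Let $A^\vartheta_j=\vartheta+[j\ell,(j+1)\ell)$, with $j$ taken modulo $n$. Apply Lemma \ref{l52} to the arcs $A^\vartheta_{j-1}$, $A^\vartheta_j$, with $c=u(\vartheta+j\ell)$. Then $O^2$ is at most $\ell$ times the integral of $(u')^2$ over these two arcs, so that
\begin{equation}
\label{d1}
\sum_j\bE_s\big[\{(\partial_j-\partial_{j-1})f^\vartheta(\bS^\vartheta)\}^2\big]\;\le\;8\,C_0^2\,\ell\;\bE_s\|u\|^2\;.
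\end{equation}
Let $\Psi^\vartheta$ approximate $f^\vartheta$ as in \eqref{smooth}, with the same cutoff and the same mollifier for all $\vartheta$. Its derivatives are bounded uniformly in $\vartheta$, and by dominated convergence \eqref{smooth} also holds after integration in $\vartheta$.

Let $\kappa_\delta$ be a smooth approximation of the identity on $\bb T$, let $\varphi^\vartheta_j=\kappa_\delta*\one_{A^\vartheta_j}$, and set
\begin{equation*}
H\;=\;\frac1\ell\int_0^\ell\Psi^\vartheta\big(Y(\varphi^\vartheta_1),\dots,Y(\varphi^\vartheta_n)\big)\,d\vartheta\;.
\end{equation*}
This is an average of elements of $\ms C$ with bounded energy, so $H\in\ms D$. The derivative of $\varphi^\vartheta_j$ is $\kappa_\delta(\cdot-\vartheta-j\ell)-\kappa_\delta(\cdot-\vartheta-(j+1)\ell)$. Hence $(\nabla H)'$ is the convolution of $\kappa_\delta$ with the function whose value at $\vartheta+j\ell$ is $\ell^{-1}(\partial_j-\partial_{j-1})\Psi^\vartheta$. By Young's inequality,
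\begin{equation*}
\|\nabla H\|^2\;\le\;\frac1{\ell^2}\int_0^\ell\sum_j\{(\partial_j-\partial_{j-1})\Psi^\vartheta\}^2\,d\vartheta\;.
\end{equation*}
As $\delta\downarrow0$, the arguments $Y(\varphi^\vartheta_j)$ converge in probability to $S_{A^\vartheta_j}$. We let $\delta\downarrow0$ and then $\Psi^\vartheta\to f^\vartheta$. By \eqref{d1}, $F_n\in\ms D$ and $\mc E(F_n)\le8C_0^2\,\bE_s\|u\|^2$.

\smallskip\noindent\emph{The case $d\ge2$.} Since $\sum_j\partial_jf=0$, Lemma \ref{l52} with $c=0$ gives
\begin{equation}
\label{d2}
\sum_j\bE_s[(\partial_jf)^2]\;=\;\frac1{2n}\sum_{j,k}\bE_s[\{(\partial_j-\partial_k)f\}^2]\;\le\;4\,C_0^2\;\bE_s\|u\|^2\;.
\end{equation}
Let $\Psi$ be as in \eqref{smooth}. Let $\chi_\delta$ be a smooth function which vanishes on $(-\infty,\delta]$, is the identity on $[2\delta,\infty)$, and satisfies $|\chi_\delta'|\le C$ and $0\le\chi_\delta(m)\le m$ for $m>0$. Put
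\begin{equation*}
\iota_{ij}=\one\{x_i\in A_j\}-\frac1n\;,\qquad S^\delta_j=\frac sn+\sum_i\chi_\delta(m_i)\,\iota_{ij}\;,\qquad H=\bE_s[\Psi(\bS^\delta)\,|\,X]\;.
\end{equation*}
As the marks are independent and uniform given $X$, $H$ belongs to $\ms C$ and
\begin{equation*}
\frac{\partial H}{\partial m_i}\;=\;\chi_\delta'(m_i)\sum_j\bE_s\big[\,\iota_{ij}\,\partial_j\Psi(\bS^\delta)\,\big|\,X\big]\;.
\end{equation*}
For fixed $j$, the variables $\iota_{ij}$, $i\ge1$, are conditionally orthogonal, with variance at most $1/n$. By the Cauchy--Schwarz inequality in $j$ and Bessel's inequality in $i$,
\begin{equation*}
\|\nabla H\|^2\;\le\;C\,n\sum_j\sum_i\bE_s[\iota_{ij}\,\partial_j\Psi(\bS^\delta)\,|\,X]^2\;\le\;C\sum_j\bE_s[\{\partial_j\Psi(\bS^\delta)\}^2\,|\,X]\;.
\end{equation*}
We have $S_{A_j}=s/n+\sum_im_i\,\iota_{ij}$. The conditional second moment of $S_{A_j}-S^\delta_j$ is thus at most $\sum_im_i^2\one\{m_i\le2\delta\}$, and $\bS^\delta\to\bS$ in probability. We let $\delta\downarrow0$ and then $\Psi\to f$, and conclude by \eqref{d2}.
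\end{proof}

\begin{proof}[Proof of Theorems \ref{t3} and \ref{t1}]
We claim that $\bE_s[F\,|\,\bS]\to F$ in $L^2(\bP_s)$ as $n\uparrow\infty$, uniformly over the partitions. By density, it is enough to check this for a bounded Lipschitz function of finitely many variables $Y(\varphi)$, with $\varphi$ smooth. Such a $\varphi$ is uniformly close to a function $\varphi_n$ which is constant on the arcs. The variable $Y(\varphi_n)$ is a function of $\bS$, and $Y(\varphi-\varphi_n)\to0$ in probability. This proves the claim.

It follows that $F_n\to F$ in $L^2(\pi_s)$. By Lemma \ref{l53} and lower semicontinuity, $F\in\ms D$, and $\nabla F=u$ by Lemma \ref{l51}. This is Theorem \ref{t3}.

In Theorem \ref{t1}, only the ergodicity remains to be proved. By the spectral theorem, we have to show that a function $F\in\ms D$ with $\mc E(F)=0$ is constant. Truncating $F$, we may assume that it is bounded. By Lemma \ref{l52} with $u=0$ and $c=0$, $f$ is constant on the convex set $\ms O$. By the claim, $F$ is constant.
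\end{proof}

\section{Convergence of the Dirichlet forms}
\label{sec6}

Denote by $D_N$ the Dirichlet form of $\mc L_N$ in $L^2(\mu_N)$. By Proposition \ref{p31} and Skorohod's theorem, we may construct $\eta^L$, $\xi^L$ and $X$, with laws $\mu_N$, $\mu_{N-1}$ and $\pi_s$, on one probability space, in such a way that $X_L(\eta^L)$ and $X_L(\xi^L)$ converge to $X$ almost surely. Expectation on this space is denoted by $E$, and we omit the superscript $L$. Functions on $E_N$ are evaluated at $\eta$, and functions on $E_{N-1}$ at $\xi$.

A sequence $W_L$ which is bounded in $L^2$ has a weakly convergent subsequence. We call the conditional expectation of its limit, given $X$, a \emph{limit point} of $W_L$. This notion of convergence is that of \cite{ks}. If $W$ is a limit point, then along the subsequence $E[W_L\Phi_L]\to E[W\Phi(X)]$ whenever $\Phi_L\to\Phi(X)$ in $L^2$.

\begin{proposition}
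\label{p61}
Let $f_L:E_N\to\bb R$ be uniformly bounded functions such that $\theta_LD_N(f_L)$ is bounded. Every limit point $F$ of $f_L$ has a weak gradient $u$. Moreover, along a further subsequence, for every $H\in\ms C$ there are functions $H_L:E_N\to\bb R$ such that $H_L\to H(X)$ in $L^2$ and
\begin{equation}
\label{cross}
\theta_L\,D_N(f_L,H_L)\;\longrightarrow\;\bE_s\big[\langle u,\nabla H\rangle\big]\;.
\end{equation}
\end{proposition}

For $f:E_N\to\bb R$ and $\xi\in E_{N-1}$, define a mean zero function on the torus by
\begin{equation*}
(\nabla_Lf)(\xi,x)\;=\;K\,\Big\{f(\xi+\dd_x)-\frac1V\sum_yf(\xi+\dd_y)\Big\}\;.
\end{equation*}
For functions on the torus, let $\langle v,v'\rangle_L=R_L\sum\{v(x)-v(y)\}\{v'(x)-v'(y)\}$, where the sum runs over the edges $\{x,y\}$, and let $\|\cdot\|_L$ be the associated seminorm. Since $\mu_N(\xi+\dd_x)\,g(\xi_x+1)=(Z_{N-1}/Z_N)\,\mu_{N-1}(\xi)$,
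\begin{equation}
\label{form}
\theta_L\,D_N(f,f')\;=\;\frac{Z_{N-1}}{Z_N}\;E\big[\langle\nabla_Lf,\nabla_Lf'\rangle_L\big]\;,
\end{equation}
and $Z_{N-1}/Z_N\to1$. Set $u_L=\nabla_Lf_L$ and $u_{L,i}=u_L(\xi,z_i)$, where $z_i$ is the $i$-th most occupied site of $\xi$. By assumption, $E\|u_L\|_L^2$ is bounded.

For $d\ge2$, let $\Gamma=G_L/R_L$. For every function $v$ on the torus,
\begin{equation}
\label{green}
\langle v,\Gamma(\cdot-x)\rangle_L\;=\;v(x)-\frac1V\sum_yv(y)\;,\qquad\text{and}\qquad\|\Gamma\|_L=1\;.
\end{equation}
We use the classical estimates
\begin{equation}
\label{gest}
G_L(y)=\frac1{2\pi}\log\frac L{1+|y|}+O(1)\;\;(d=2)\;,\qquad|G_L(y)|\le\frac C{(1+|y|)^{d-2}}\;\;(d\ge3)\;,
\end{equation}
where $|y|$ is the distance to the origin. They follow from the local limit theorem for the simple random walk \cite{ll}. In every dimension, $\max_x|u_L(\xi,x)|\le\|u_L\|_L$. This is the Cauchy--Schwarz inequality, combined with \eqref{green} if $d\ge2$.

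\begin{lemma}
\label{l62}
Along a subsequence, each $u_{L,i}$ has a limit point $u_i$. These limit points are the values of an element $u$ of $L^2(\pi_s;\bb H)$, which is the weak gradient of $F$.
\end{lemma}

\begin{proof}
If $d=1$, identify $u_L(\xi,\cdot)$ with its linear interpolation on $\bb T$. This is an element of $\bb H$ with norm $\|u_L\|_L$. Let $u\in L^2(\pi_s;\bb H)$ be a limit point. Evaluation at $x$ is a bounded functional on $\bb H$, continuous in $x$, and $z_i/L\to x_i$. Hence $u(x_i)$ is the limit point of $u_{L,i}$.

If $d\ge2$, we obtain the $u_i$ by a diagonal argument. Fix $k$. By Proposition \ref{p31}(a),(c), with probability tending to one the sites $z_1,\dots,z_k$ are at mutual distances at least $L/\log L$. On this event $\Gamma(z_i-z_j)=o(1)$ for $i\ne j$, by \eqref{gest}. By \eqref{green}, the functions $\Gamma(\cdot-z_i)$ are then asymptotically orthonormal, and $\sum_{i\le k}u_{L,i}^2\le2\|u_L\|_L^2$ for $L$ large. The complementary event does not affect the weak limits. Thus $\sum_{i\le k}E[u_i^2]\le2\sup_LE\|u_L\|_L^2$, and $u\in L^2(\pi_s;\ell^2)$.

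We now check \eqref{ibp}. Fix $\Xi$ and $\psi$, independent of the marks if $d\ge2$. Fix two sites $x\ne y$ and a configuration $\zeta$ of $|\zeta|$ particles on the other sites. Write $f_L(j,l)$ for the value of $f_L$ when $x$ and $y$ hold $j$ and $l$ particles, and $\psi_{j,l}$ for $\psi(x/L,y/L,j/K,l/K)$. A summation by parts gives, for $L$ large,
\begin{multline*}
\sum_{j+l=N-1-|\zeta|}\psi_{j,l}\;K\{f_L(j+1,l)-f_L(j,l+1)\}\\
=\;\sum_{j+l=N-|\zeta|}K\{\psi_{j-1,l}-\psi_{j,l-1}\}\,f_L(j,l)\;.
\end{multline*}
Multiply by $(VK)^{-2}Z_N^{-1}\prod_{z\ne x,y}\nu(\zeta_z)$ and by $\Xi$, evaluated at the rescaled and ordered atoms of $\zeta$, and sum over $x$, $y$ and $\zeta$. By \eqref{nu} and Proposition \ref{p31}(b), we get
\begin{multline*}
E\Big[\sum_{i\ne j}(m^L_im^L_j)^\alpha\,\Xi\,\psi\,(u_{L,i}-u_{L,j})\Big]\\
=\;-\,E\Big[f_L\sum_{i\ne j}(m^L_im^L_j)^\alpha\,\Xi\;(\partial_m-\partial_{m'})\psi\Big]+o(1)\;.
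\end{multline*}
Here the atoms are those of $\xi$ on the left and those of $\eta$ on the right. Since $\psi$ has compact support and $|u_{L,i}|\le\|u_L\|_L$, Proposition \ref{p31}(b) shows that the terms with $\max\{i,j\}>k$ contribute little, uniformly in $L$, when $k$ is large. The coefficients of the other terms converge in $L^2$. Letting $L\uparrow\infty$ and then $k\uparrow\infty$, we obtain \eqref{ibp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p61}]
It remains to construct $H_L$. If $d=1$ and $H=\Psi(Y(\varphi_1),\dots,Y(\varphi_k))$, take $H_L=\Psi(Y_L(\varphi_1),\dots,Y_L(\varphi_k))$. By the mean value theorem,
\begin{equation*}
LK\,\{H_L(\xi+\dd_{x+1})-H_L(\xi+\dd_x)\}\;=\;\sum_j\partial_j\Psi\big(Y_L(\varphi_1),\dots,Y_L(\varphi_k)\big)\,\varphi_j'(x/L)+o(1)\;,
\end{equation*}
uniformly in $\xi$ and $x$. Thus $\nabla_LH_L\to\nabla H$ in $L^2$, as $\bb H$-valued variables, and \eqref{cross} follows from \eqref{form}.

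Assume that $d\ge2$. As in the test functions of \cite{bl}, the size of a cluster has to be corrected by the particles around it, weighted by an equilibrium potential. Let $\eps_L=(\log L)^{-1/2}$ and
\begin{equation*}
h\;=\;\frac{(\Gamma-\eps_L)_+}{1-\eps_L}\;.
\end{equation*}
Then $0\le h\le1$ and $h(0)=1$. We have $\Gamma-(1-\eps_L)h=\min\{\Gamma,\eps_L\}$ and, by \eqref{green} and \eqref{gest},
\begin{equation*}
\|\min\{\Gamma,\eps_L\}\|_L^2\;\le\;\langle\min\{\Gamma,\eps_L\},\Gamma\rangle_L\;\le\;\eps_L+\frac1V\sum_y|\Gamma(y)|\;\longrightarrow\;0\;.
\end{equation*}
Hence $\|h-\Gamma\|_L\to0$. By \eqref{gest} again, the support of $h$ has $V_h$ points, where $V_h/V$ tends to zero faster than any power of $1/\log L$.

Let $\delta$ be the threshold in the definition of $H$. Choose a smooth function $\phi$ with bounded derivative such that $|\phi|\le\delta/2$ and $\phi(t)=t$ for $|t|\le\delta/4$. Define
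\begin{equation*}
\Delta_x(\eta)=\frac1K\sum_{y\ne x}h(y-x)\,(\eta_y-b_L)\;,\qquad\tilde m_x(\eta)=\frac{\eta_x}K+\phi(\Delta_x(\eta))\;,
\end{equation*}
and $H_L(\eta)=H\big((\tilde m_x(\eta))_{x\in\bb T^d_L}\big)$. Let $\mc A=\{x:\xi_x\ge\delta K/3\}$. For $L$ large, only the sites of $\mc A$ contribute to $H_L(\xi+\dd_y)$, whatever $y$ is.

Let $\mc G$ be the event that $|\Delta_x(\xi)|\le\eps_L$ for all $x\in\mc A$. Under the product measure, $\Delta_x$ is independent of $\xi_x$. With probability at least $1-CV_h/V$, no site in the sum which defines $\Delta_x$ holds more than $K$ particles. After truncation at $K$, this sum is centered and has variance at most $CV_h/V$. By Proposition \ref{p31}(a) and a union bound over $x$, the event $\mc G^c$ has probability at most $CV_h/(V\eps_L^2)$, which is smaller than any power of $1/\log L$. The same estimate holds for $\eta$. In particular, $H_L\to H(X)$ in $L^2$.

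On every configuration, the chain rule gives
\begin{equation*}
\|\nabla_LH_L\|_L\;\le\;C\,|\mc A|\,\big(\|h\|_L+\|\one_{\{0\}}\|_L\big)\;\le\;C\,|\mc A|\,(\log L)^{1/2}\;.
\end{equation*}
By Proposition \ref{p31}(b), $\mc G^c$ therefore contributes $o(1)$ to $E\langle u_L,\nabla_LH_L\rangle_L$. On $\mc G$, we have $\tilde m_x(\xi+\dd_y)=\tilde m_x(\xi)+h(y-x)/K$ for $x\in\mc A$, and $|\tilde m_x(\xi)-\xi_x/K|\le\eps_L$. Applying the mean value theorem along each edge, we obtain
\begin{equation*}
\Big\|\,\nabla_LH_L-\sum_i\frac{\partial H}{\partial m_i}(X_L(\xi))\;\Gamma(\cdot-z_i)\,\Big\|_L\;\le\;C\,|\mc A|^2\,\big\{\eps_L+K^{-1}+\|h-\Gamma\|_L\big\}\;.
\end{equation*}
By \eqref{form} and \eqref{green},
\begin{equation*}
\theta_L\,D_N(f_L,H_L)\;=\;E\Big[\sum_i\frac{\partial H}{\partial m_i}(X_L(\xi))\;u_{L,i}\Big]+o(1)\;.
\end{equation*}
As in Lemma \ref{l62}, the right hand side converges to $\bE_s\langle u,\nabla H\rangle$.
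\end{proof}

\section{Proof of Theorem \ref{t2}}
\label{sec7}

Let $P^L_t$ be the semigroup generated by $\theta_L\mc L_N$. Fix $\lambda>0$ and a bounded continuous function $\Phi$, and write $\Phi_L=\Phi(X_L)$. The function $f_L=(\lambda-\theta_L\mc L_N)^{-1}\Phi_L$ satisfies $|f_L|\le\|\Phi\|_\infty/\lambda$ and $\theta_LD_N(f_L)\le\|\Phi\|_\infty^2/\lambda$. Let $F$ be a limit point of $f_L$. Testing the resolvent equation against the functions $H_L$ of Proposition \ref{p61}, we find that
\begin{equation*}
\lambda\,\bE_s[FH]+\bE_s[\langle u,\nabla H\rangle]\;=\;\bE_s[\Phi H]\qquad\text{for all $H\in\ms C$}\;,
\end{equation*}
where $u$ is the weak gradient of $F$. By Theorem \ref{t3}, $F\in\ms D$ and $u=\nabla F$. Since $\ms C$ is dense in $\ms D$, $F=\int_0^\infty e^{-\lambda t}P_t\Phi\,dt$. The limit point is thus unique.

It follows that the Laplace transform of $t\mapsto E[\Phi_L\,P^L_t\Phi_L]$ converges to that of $t\mapsto\bE_s[\Phi\,P_t\Phi]$. These functions are bounded and, by reversibility, nonincreasing, and the second one is continuous. Hence they converge pointwise. By polarization, for bounded continuous $\Phi$, $\Phi'$ and $t\ge0$,
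\begin{equation}
\label{two}
E[\Phi'_L\,P^L_t\Phi_L]\;\longrightarrow\;\bE_s[\Phi'\,P_t\Phi]\;.
\end{equation}
As $E[(P^L_t\Phi_L)^2]=E[\Phi_LP^L_{2t}\Phi_L]$, we deduce that
\begin{equation*}
E[(P^L_t\Phi_L-\Phi'_L)^2]\;\longrightarrow\;\bE_s[(P_t\Phi-\Phi')^2]\;.
\end{equation*}
Choosing $\Phi'$ close to $P_t\Phi$ in $L^2(\pi_s)$, we conclude that $P^L_t\Phi_L\to(P_t\Phi)(X)$ in $L^2$.

The semigroups are contractions and bounded continuous functions are dense in $L^2(\pi_s)$. Therefore $P^L_tW_L\to(P_tW)(X)$ in $L^2$ whenever $W_L\to W(X)$ in $L^2$. This convergence is also preserved under multiplication by $\Phi_L$. By induction on $k$, for bounded continuous $\Phi^0,\dots,\Phi^k$,
\begin{equation*}
E\big[\Phi^0_L\,P^L_{t_1}\big(\Phi^1_L\cdots P^L_{t_k}\Phi^k_L\big)\big]\;\longrightarrow\;\bE_s\big[\Phi^0\,P_{t_1}\big(\Phi^1\cdots P_{t_k}\Phi^k\big)\big]\;.
\end{equation*}
This is the convergence of the finite dimensional distributions.

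It remains to prove tightness when $d=1$. We use the forward--backward martingale decomposition of Lyons and Zheng \cite{lz}. For a smooth function $\varphi$, let $Y_{L,t}(\varphi)$ be the field $Y_L(\varphi)$ at time $t\theta_L$, and let $M_t(\varphi)$ be its Dynkin martingale. Let $\hat M_t(\varphi)$ be the Dynkin martingale of the process reversed in time from $T$. By reversibility it has the same law as $M_t(\varphi)$. The drift terms cancel, and at continuity times
\begin{equation*}
Y_{L,t}(\varphi)-Y_{L,0}(\varphi)\;=\;\frac12\,\big\{M_t(\varphi)+\hat M_{T-t}(\varphi)-\hat M_T(\varphi)\big\}\;.
\end{equation*}
The jumps of $M(\varphi)$ are at most $\|\varphi'\|_\infty/(KL)$. Its predictable quadratic variation grows at rate
\begin{equation*}
\frac{\theta_L}{K^2}\sum_x\sum_{y\sim x}g(\eta_x)\,\{\varphi(y/L)-\varphi(x/L)\}^2\;\le\;2\,\|g\|_\infty\,\|\varphi'\|_\infty^2\;.
\end{equation*}
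Hence $M(\varphi)$ and $\hat M(\varphi)$ are tight with continuous limit points, and so is $Y_{L,\cdot}(\varphi)$. For the $k$-th Fourier mode $\varphi_k$, Doob's inequality gives
\begin{equation*}
E\Big[\sup_{t\le T}|Y_{L,t}(\varphi_k)-Y_{L,0}(\varphi_k)|^2\Big]\;\le\;C\,T\,k^2\;.
\end{equation*}
The series $\sum_kk^2(1+k^2)^{-2}$ converges, and $Y_{L,0}$ is tight in $H^{-1}(\bb T)$. The density field is therefore tight in $D([0,T],H^{-2}(\bb T))$, and its limit points have continuous paths. They are determined by the finite dimensional distributions, and Theorem \ref{t2} is proved.

Finally, Corollary \ref{c1} follows from \eqref{two} and the monotonicity of $E[\Phi_LP^L_t\Phi_L]$ in $t$. Indeed, $\bE_s[\Phi P_t\Phi]$ tends to $\bE_s[\Phi^2]$ as $t\downarrow0$ and, by Theorem \ref{t1}, to $\bE_s[\Phi]^2$ as $t\uparrow\infty$.

\begin{thebibliography}{99}

\bibitem{agl1} I. Armend\'ariz, S. Grosskinsky, M. Loulakis: Zero-range condensation at criticality. Stochastic Process. Appl. {\bf 123} (2013).

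\bibitem{agl2} I. Armend\'ariz, S. Grosskinsky, M. Loulakis: Metastability in a condensing zero-range process in the thermodynamic limit. Probab. Theory Related Fields {\bf 169} (2017).

\bibitem{al} I. Armend\'ariz, M. Loulakis: Thermodynamic limit for the invariant measures in supercritical zero range processes. Probab. Theory Related Fields {\bf 145} (2009).

\bibitem{bcl} J. Beltr\'an, K. Choi, C. Landim: Dimension-decaying diffusion processes as the scaling limit of condensing zero-range processes. arXiv:2601.02935.

\bibitem{bjl} J. Beltr\'an, M. Jara, C. Landim: A martingale problem for an absorbed diffusion: the nucleation phase of condensing zero range processes. Probab. Theory Related Fields {\bf 169} (2017).

\bibitem{bl} J. Beltr\'an, C. Landim: Metastability of reversible condensed zero range processes on a finite set. Probab. Theory Related Fields {\bf 152} (2012).

\bibitem{bprs} L. Bertini, E. Presutti, B. R\"udiger, E. Saada: Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE. Theory Probab. Appl. {\bf 38} (1993).

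\bibitem{clt} L. Cardoso, C. Landim, K. Tsunoda: Critical stationary fluctuations in reaction--diffusion processes. arXiv:2603.09039.

\bibitem{cpj} T. Chakraborty, P. Pradhan, K. Jain: Current fluctuations in the symmetric zero-range process below and at critical density. arXiv:2406.01346.

\bibitem{emz} M. R. Evans, S. N. Majumdar, R. K. P. Zia: Canonical analysis of condensation in factorised steady states. J. Stat. Phys. {\bf 123} (2006).

\bibitem{fot} M. Fukushima, Y. Oshima, M. Takeda: {\it Dirichlet forms and symmetric Markov processes}. Second edition, de Gruyter, 2011.

\bibitem{gk} B. V. Gnedenko, A. N. Kolmogorov: {\it Limit distributions for sums of independent random variables}. Addison-Wesley, 1954.

\bibitem{g} C. Godr\`eche: Dynamics of condensation in zero-range processes. J. Phys. A {\bf 36} (2003).

\bibitem{gss} S. Grosskinsky, G. M. Sch\"utz, H. Spohn: Condensation in the zero range process: stationary and dynamical properties. J. Stat. Phys. {\bf 113} (2003).

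\bibitem{hkst} J. Heinonen, P. Koskela, N. Shanmugalingam, J. T. Tyson: {\it Sobolev spaces on metric measure spaces}. Cambridge University Press, 2015.

\bibitem{ka} O. Kallenberg: Splitting at backward times in regenerative sets. Ann. Probab. {\bf 9} (1981).

\bibitem{kl} C. Kipnis, C. Landim: {\it Scaling limits of interacting particle systems}. Springer, 1999.

\bibitem{ks} K. Kuwae, T. Shioya: Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry. Comm. Anal. Geom. {\bf 11} (2003).

\bibitem{l} C. Landim: Metastability for a non-reversible dynamics: the evolution of the condensate in totally asymmetric zero range processes. Comm. Math. Phys. {\bf 330} (2014).

\bibitem{lms} C. Landim, D. Marcondes, I. Seo: Metastable behavior of weakly mixing Markov chains: the case of reversible, critical zero-range processes. Ann. Probab. {\bf 51} (2023).

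\bibitem{lp} G. Last, M. Penrose: {\it Lectures on the Poisson process}. Cambridge University Press, 2017.

\bibitem{ll} G. F. Lawler, V. Limic: {\it Random walk: a modern introduction}. Cambridge University Press, 2010.

\bibitem{ly} S. L. Lu, H.-T. Yau: Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. Comm. Math. Phys. {\bf 156} (1993).

\bibitem{lz} T. J. Lyons, W. Zheng: A crossing estimate for the canonical process on a Dirichlet space and a tightness result. Ast\'erisque {\bf 157--158} (1988).

\bibitem{mw} J.-C. Mourrat, H. Weber: Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$. Comm. Pure Appl. Math. {\bf 70} (2017).

\bibitem{ppy} M. Perman, J. Pitman, M. Yor: Size-biased sampling of Poisson point processes and excursions. Probab. Theory Related Fields {\bf 92} (1992).

\bibitem{pe} L. Petrov: Two-parameter family of infinite-dimensional diffusions on the Kingman simplex. Funct. Anal. Appl. {\bf 43} (2009).

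\bibitem{pi} J. Pitman: Poisson--Kingman partitions. arXiv:math/0210396.

\bibitem{res} S. I. Resnick: {\it Heavy-tail phenomena}. Springer, 2007.

\bibitem{sato} K. Sato: {\it L\'evy processes and infinitely divisible distributions}. Cambridge University Press, 1999.

\bibitem{seo} I. Seo: Condensation of non-reversible zero-range processes. Comm. Math. Phys. {\bf 366} (2019).

\bibitem{y} M. Yamazato: Unimodality of infinitely divisible distribution functions of class $L$. Ann. Probab. {\bf 6} (1978).

\bibitem{za} L. Zambotti: Fluctuations for a conservative interface model on a wall. arXiv:0711.0583.

\end{thebibliography}

\end{document}
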